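\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\bA}{\mathbf A}
\newcommand{\uA}{\underline{\mathbf A}}
\newcommand{\bD}{\mathbf D}
\newcommand{\bP}{\mathbb P}
\newcommand{\Dy}{\mathscr Q}
\newcommand{\pl}{\parallel}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\df}{def}
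\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Layer potentials with large lower order terms]{Second order elliptic operators with lower order terms of arbitrary size: Square function bounds for layer potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bortz, Hofmann, Luna Garcia, Mayboroda and Poggi proved square function bounds for the single layer potential of $-\dv(A\nabla+B_1)+B_2\cdot\nabla+V$, with complex $t$-independent coefficients, when $B_1,B_2$ are small in $L^n$ and $V$ is small in $L^{n/2}$. We remove both the smallness and the Lebesgue space hypothesis. The bounds hold whenever the operator is invertible on its energy space, which is the property used to define the layer potential. Arbitrary locally square integrable magnetic potentials are allowed, and $\R^n$ may be replaced by any open set. A consequence is the Kato square root estimate for magnetic Schr\"odinger operators with Dirichlet conditions on arbitrary open sets.
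\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the $L^2$ theory of layer potentials for operators
\begin{equation}\label{op}
\cL=-\dv(A\nabla+B_1)+B_2\cdot\nabla+V
\end{equation}
on $\R^n\times\R=\{(x,t)\}$, whose coefficients are complex and depend on $x$ only. The $(n+1)\times(n+1)$ matrix $A$ is always elliptic: for some $0<\lambda\le1\le\Lambda$,
\begin{equation}\label{ell}
\re A(x)\xi\cdot\bar\xi\ge\lambda|\xi|^2\quad(\xi\in\C^{n+1}),\qquad\|A\|_\infty\le\Lambda .
\end{equation}
Let $Y^{1,2}$ be the completion of $C_c^\infty(\R^{n+1})$ in the norm $\|\nabla U\|_2$. If $\cL:Y^{1,2}\to(Y^{1,2})^*$ is invertible, the single layer potential of $f$ is $\cS f=\cL^{-1}\operatorname{Tr}_0^*f$, where $\operatorname{Tr}_0^*f$ is the functional $\Phi\mapsto\int f\,\overline{\Phi(\cdot,0)}$. We write $\cS_tf=\cS f(\cdot,t)$.

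For $n\ge3$, Bortz, Hofmann, Luna Garcia, Mayboroda and Poggi \cite[Theorem 1.3]{BHLMP1} proved square function bounds for $\cS$ when $\|B_1\|_n+\|B_2\|_n+\|V\|_{n/2}$ is small. Smallness has two roles in their proof. It makes $\cL$ invertible, and it allows the error terms of a $Tb$ argument to be absorbed. We show that invertibility alone suffices. We also replace the Lebesgue spaces by the form bound
\begin{equation}\label{fb}
\int_{\R^n}\big(|B_1|^2+|B_2|^2+|V|\big)|u|^2\le\Lambda\int_{\R^n}|\nabla u|^2,\qquad u\in C_c^\infty(\R^n).
\end{equation}

\begin{theorem}[Square function bound without smallness]\label{thmA}
Let $n\ge3$, assume \eqref{ell} and \eqref{fb}, and suppose that $\cL:Y^{1,2}\to(Y^{1,2})^*$ is invertible. Then for each $m\ge1$ and $f\in L^2\cap L^{2n/(n+1)}$,
\[
\iint_{\R^{n+1}}\big|t^m\partial_t^m\nabla\cS_tf(x)\big|^2\,\frac{dx\,dt}{|t|}\approx\|f\|_2^2,
\]
with constants depending only on $m,n,\lambda,\Lambda$ and $\|\cL^{-1}\|$.
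\end{theorem}

Condition \eqref{fb} holds, for some $\Lambda$, for all $B_1,B_2\in L^{n,\infty}$ and $V\in L^{n/2,\infty}$. The form need not be coercive. One example is $-\Delta+c|x|^{-2}$ for any complex $c\notin(-\infty,-(n-2)^2/4]$, which is invertible by Hardy's inequality. Another is $-(\nabla-i{\bf a})\cdot A(\nabla-i{\bf a})$ for real ${\bf a}\in L^n(\R^n)^{n+1}$ of any size, which is coercive by the diamagnetic and Sobolev inequalities.

Even \eqref{fb} can be dropped, if the lower order terms are built into the energy space. Let $n\ge2$, let $\Omega\subseteq\R^n$ be any open set, and let $a\in L^2_{\rm loc}(\Omega;\R^n)$ and $0\le W\in L^2_{\rm loc}(\Omega)$. Put
\[
\nabla_a=\nabla_x-ia,\qquad Du=(\nabla_au,Wu),\qquad\bD U=(\partial_tU,DU),
\]
and let $\cE$ be the completion of $C_c^\infty(\Omega\times\R)$ in the norm $\|\bD U\|_2$. Let $\bA=\bA(x)$ be an $(n+2)\times(n+2)$ matrix with $\|\bA\|_\infty\le\Lambda$, whose upper left $(n+1)\times(n+1)$ block $A$ satisfies \eqref{ell}. Define $\cL:\cE\to\cE^*$ by
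\begin{equation}\label{gen}
\langle\cL U,\Phi\rangle=\iint_{\Omega\times\R}\bA\bD U\cdot\overline{\bD\Phi}.
\end{equation}
This is \eqref{op} with $\nabla_x$ replaced by $\nabla_a$, with Dirichlet conditions on $\partial\Omega\times\R$, and with $|B_1|+|B_2|\lesssim W$ and $|V|\lesssim W^2$. Since one may take $W=|B_1|+|B_2|+|V|^{1/2}$, all $B_1,B_2\in L^2_{\rm loc}$ and $V\in L^1_{\rm loc}$ fit this description. The layer potentials $\cS$ and $\mathcal D^+$ are defined from $\cL^{-1}$ in Section \ref{sec4}.

\begin{theorem}[Square function bound for arbitrary potentials]\label{thmB}
Suppose that the operator \eqref{gen} is invertible, and let $\Gamma=\|\cL^{-1}\|$. Then for each $m\ge1$ and $f\in L^2\cap L^{2n/(n+1)}(\Omega)$,
\[
\iint_{\Omega\times\R}\big|t^m\partial_t^m\bD\cS_tf(x)\big|^2\,\frac{dx\,dt}{|t|}\approx\|f\|_2^2 .
\]
The constants depend only on $m,n,\lambda,\Lambda,\Gamma$, and not on $\Omega$, $a$ or $W$.
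\end{theorem}

The hypotheses are the same for $\cL$ and $\cL^*$. They also give control of slices and of the double layer potential.

\begin{theorem}[Horizontal slices and the double layer potential]\label{thmC}
In the situation of Theorem \ref{thmB}, $\sup_{t\ne0}\|\bD\cS_tf\|_2\approx\|f\|_2$, and $\bD\cS_tf$ converges in $L^2$ as $t\to0^+$ and as $t\to0^-$. Moreover, for $\varphi\in C_c^\infty(\Omega)$,
\[
\sup_{t>0}\|\mathcal D^+_t\varphi\|_2^2+\int_0^\infty\|t^m\partial_t^{m-1}\bD\mathcal D_t^+\varphi\|_2^2\,\frac{dt}t\lesssim\|\varphi\|_2^2 .
\]
\end{theorem}

For block matrices we obtain the following. Let $\cV$ be the completion of $C_c^\infty(\Omega)$ in the norm $(\|u\|_2^2+\|Du\|_2^2)^{1/2}$.

\begin{corollary}[Kato square root estimate]\label{kato}
Let $\mathsf d$ be an $(n+1)\times(n+1)$ matrix on $\Omega$ with $\|\mathsf d\|_\infty\le\Lambda$, whose upper left $n\times n$ block is elliptic as in \eqref{ell}. Suppose that $\re\langle\mathsf dDu,Du\rangle\ge\lambda\|Du\|_2^2$ on $\cV$. Then $L=D^*\mathsf dD$ satisfies $\dom\sqrt L=\cV$ and
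\[
\|\sqrt Lu\|_2\approx\|(\nabla-ia)u\|_2+\|Wu\|_2,
\]
with constants depending only on $n,\lambda,\Lambda$. Taking $a=0$ and $W=0$, the square root of a scalar elliptic operator with Dirichlet conditions has domain $W_0^{1,2}(\Omega)$ for every open set $\Omega$.
\end{corollary}

The difficulty in the proof is that constants are not solutions. We measure this on a cube $Q$ by the least normalized energy $\delta_Q$ of a function of size one. When $\delta_Q$ is small, a near minimizer $h_Q$ takes the place of the function $1$, and functions of finite energy are close to $h_Q$ times an affine function. The linear part of that affine function is handled by the known theorem for $-\dv A\nabla$. The constant part leaves a scalar weight of size at most $\delta_Q$, which is not summable over scales. However, a Hardy inequality holds with the weight $\delta_Q^2$, and a Bellman function turns a $Tb$ testing condition into exactly this gain.

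Section \ref{sec2} fixes notation. Section \ref{sec3} contains a Caccioppoli inequality, the construction of $h_Q$ and the Hardy inequality. In Section \ref{sec4} we relate the layer potentials to a first order operator, whose quadratic estimate is proved in Section \ref{sec5}. The results above are deduced in Section \ref{sec6}.

We turn to earlier work. Without lower order terms, the theory rests on the solution of the Kato problem \cite{AHLMT}. Layer potentials were studied in \cite{AAAHK,GH} under De Giorgi--Nash--Moser bounds. Ros\'en \cite{Ros} treated all complex elliptic $A$ by means of the first order approach of \cite{AKM,AAM}. We use that approach, and we use its quadratic estimate as a black box.

With lower order terms, the stability of square root domains was studied in \cite{GHN}. The sequel \cite{BHLMP2} to \cite{BHLMP1} proves non-tangential maximal estimates, still for small coefficients. Bailey \cite{Bai} proved the Kato estimate for a class of potentials containing $RH_2$. Morris and Turner \cite{MT} obtained first order quadratic estimates for coercive operators without drift terms, when $V$ is in a reverse H\"older class or, for $n\ge5$, in $L^{n/2}$; see also \cite{DM}. The adapted gradient $(\nabla,W)$ comes from \cite{Bai,MT}, and our division of cubes into good and bad is a variant of the one in \cite{MT}. Our testing functions follow the pattern of \cite{AHLMT}. Bellman function proofs of Carleson embeddings are in the tradition of \cite{NTV}, and Proposition \ref{hardy} is related to the capacitary inequalities of \cite{Maz}.

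On open sets, the Kato estimate is known when the Dirichlet boundary is Ahlfors--David regular \cite{BEH,BHSTW}. A statement for arbitrary open sets and potentials was announced in the preprint \cite{BO}. As far as we know that argument was withdrawn, and the later papers just cited retain their geometric hypotheses. Nothing from \cite{BO} is used here. We do not address systems, distributional drifts, or non-tangential maximal estimates.

\section{Preliminaries}\label{sec2}

From now on we work in the setting of Theorem \ref{thmB}, with these conventions.
\begin{itemize}
\item Implicit constants depend only on $n,\lambda,\Lambda,\Gamma$, unless stated otherwise.
\item Functions on $\Omega$ are extended by zero, except that $\bA$ is extended by the identity. We write $\|f\|_E$ for the $L^2(E)$ norm, $\|f\|=\|f\|_{\R^n}$, and $(f)_E$ for the mean over $E$. The orthogonal projection of $L^2(E)$ onto affine functions is $\pi_E$.
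\item Vectors are split as $X=(X_\perp,X_\pl)$, where $X_\perp$ is the first ($t$) component.
\item $\Dy$ is the family of dyadic cubes in $\R^n$, and $\Dy(S)$ consists of those contained in $S$. A cube $Q$ has side $\ell(Q)$, centre $x_Q$ and parent $\widehat Q$. The open concentric cube of side $\rho\ell(Q)$ is $\rho Q$.
\item The hypotheses are invariant under translations and dilations. In estimates on one cube we may therefore take $\ell(Q)=1$ and $x_Q=0$. We call such a cube \emph{normalized}.
\item The \emph{flat case} is $\Omega=\R^n$, $a=0$, $W=0$, with the same $A$ and with the last component of $D$ deleted. There $\Gamma\le1/\lambda$.
\end{itemize}

The operator $D$ is closed on $\cV\subset L^2(\Omega)$, and we set $H=D^*D$. For $u,v\in\cV$ and bounded Lipschitz $\eta$, we have $\eta u\in\cV$, $u\bar v\in W^{1,1}(\R^n)$, $|u|\in W^{1,2}(\R^n)$, and
\begin{equation}\label{rules}
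D(\eta u)=\eta Du+u(\nabla\eta,0),\qquad\nabla(u\bar v)=\bar v\nabla_au+u\overline{\nabla_av},\qquad\big|\nabla|u|\big|\le|\nabla_au| .
\end{equation}
These rules are elementary on $C_c^\infty(\Omega)$ and pass to the limit. The third shows that $H$ is injective. The first two give, for real $\eta\in C_c^\infty(\R^n)$,
\begin{equation}\label{bochner}
\re\langle Dv,D(\eta v)\rangle=\int\eta|Dv|^2-\frac12\int|v|^2\Delta\eta .
\end{equation}

For open $O\subset\R^n$, let $\cV_c(O)$ consist of the elements of $\cV$ with compact support in $O$. With $\ell$ the side of the dyadic cube under discussion, set
\[
\|\phi\|_{-1,O}=\sup\big\{|\langle\phi,\psi\rangle|:\psi\in\cV_c(O),\ \|\psi\|^2+\ell^2\|D\psi\|^2\le1\big\}.
\]
For $F\in L^2$ we regard $D^*F$ as the functional $\psi\mapsto\langle F,D\psi\rangle$, so that $\ell\|D^*F\|_{-1,O}\le\|F\|_O$.

\subsection{Littlewood--Paley theory and other classical tools}
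Let $R_\ell=(1+\ell^2H)^{-1}$. The spectral theorem gives
\begin{equation}\label{LP}
\sum_{\ell\in2^{\mathbb Z}}\ell^{-2}\|u-R_\ell u\|^2\lesssim\|Du\|^2,\qquad\sum_{\ell\in2^{\mathbb Z}}\ell^2\|DR_\ell f\|^2\lesssim\|f\|^2 .
\end{equation}
Dorronsoro's estimate \cite{Dor} says that, for $K\ge1$ and $w\in W^{1,2}(\R^n)$,
\begin{equation}\label{dor}
\sum_{Q\in\Dy}\ell(Q)^{-2}\|w-\pi_{KQ}w\|_{KQ}^2\lesssim_K\|\nabla w\|^2 .
\end{equation}
Numbers $\omega_Q\ge0$ form a \emph{Carleson sequence} if $\sum_{Q\in\Dy(S)}\omega_Q|Q|\lesssim|S|$ for all $S\in\Dy$. Then Carleson's lemma and the maximal theorem give, for $1\le r<2$,
\begin{equation}\label{carl}
\sum_{Q\in\Dy}\omega_Q|Q|\,(|f|^r)_{KQ}^{2/r}\lesssim_{K,r}\|f\|^2 .
\end{equation}
Ne\v cas' inequality \cite{Nec} says that $\|z-(z)_O\|_O\lesssim\|\nabla z\|_{W^{-1,2}(O)}$ for $z\in L^2(O)$ on a cube $O$ of size about one.

Finally, by Meyers' estimate (\cite{Mey}, \cite[Chapter V]{Gia}) there is $s=s(n,\lambda,\Lambda)>2$ with the following property. If $A_0$ is elliptic as in \eqref{ell} and $\dv(A_0\nabla b+F)=0$ in a cube $O$, then $\|b\|_{W^{1,s}(O')}\lesssim_{O,O'}\|b\|_{W^{1,2}(O)}+\|F\|_\infty$ for $O'\Subset O$. We fix such an $s$ with $s<2n/(n-1)$, and define
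\[
\frac1r=\frac1s+\frac1n,\qquad\theta=\frac12-\frac1s .
\]
Then $1<r<2$, $0<\theta<1/2$, and $W^{1,r}\subset L^s$ on cubes.

\section{Elliptic theory estimates}\label{sec3}

\subsection{A Caccioppoli-type inequality}
For $\tau\in\R$ and $w\in\cV$ let $\bD_\tau w=(i\tau w,Dw)$. Let $\bP_\tau$ be the orthogonal projection onto the closure $\mathcal R_\tau$ of the range of $\bD_\tau$. The range is closed if $\tau\ne0$. Put $L_\tau=\bD_\tau^*\bA\bD_\tau:\cV\to\cV^*$, where $\bD_\tau^*F=-i\tau F_\perp+D^*F_\pl$.

\begin{lemma}[Invertibility at each frequency]\label{freq}
For every $\tau\in\R$, the operator $\bP_\tau\bA$ is invertible on $\mathcal R_\tau$, and its inverse has norm at most $\Gamma$. In particular, for $\tau\ne0$ and $F\in L^2(\Omega)^{n+2}$, the equation $L_\tau w=\bD_\tau^*F$ has a unique solution $w\in\cV$, and $\|\bD_\tau w\|\le\Gamma\|F\|$.
\end{lemma}

\begin{proof}
For $\tau\ne0$ we have $\bP_\tau=\bD_\tau(\tau^2+H)^{-1}\bD_\tau^*$. By the polar decomposition of $D$, the spectral theorem and the injectivity of $H$, the map $\tau\mapsto\bP_\tau$ is strongly continuous on all of $\R$. Apply $\|U\|_\cE\le\Gamma\|\cL U\|_{\cE^*}$ to $U=\zeta(t)w(x)$, with $\zeta$ a Schwartz function. Plancherel's theorem gives
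\[
\int|\hat\zeta(\tau)|^2\|\bD_\tau w\|^2\,d\tau\le\Gamma^2\int|\hat\zeta(\tau)|^2\|\bP_\tau\bA\bD_\tau w\|^2\,d\tau .
\]
Letting $\hat\zeta$ concentrate at a point, we get $\|\bD_\tau w\|\le\Gamma\|\bP_\tau\bA\bD_\tau w\|$ for every $\tau$. The same holds for $\bA^*$, and the two lower bounds give invertibility.
\end{proof}

Let $p,b\in\cV$ and $k=\bA(p,Db)$. Where $Dp=0$ and $D^*k_\pl=0$, the function $b+tp$ is a solution with conormal derivative $k_\perp$. The next definition measures the distance from a pair $(\phi,u)$ to the Cauchy data of such a solution.

\begin{definition}[Defect]
For $\phi\in L^2(\Omega)$, $u,p,b\in\cV$ and $k=\bA(p,Db)$, set
\[
\df_O(\phi,u;p,b)=\ell^{-1}\|u-b\|_O+\ell\|Dp\|_O+\|\phi-k_\perp\|_{-1,O}+\ell\|D^*k_\pl\|_{-1,O}.
\]
For $Q\in\Dy$, let $\alpha_Q(\phi,u)=\inf_{p,b}\df_{5Q}(\phi,u;p,b)$, with $\ell=\ell(Q)$.
\end{definition}

Both quantities are seminorms. They depend only on restrictions to $O$ and $5Q$ respectively, so we omit cutoffs supported farther out. The choices $(p,b)=(0,0)$ and $(0,u)$ give
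\begin{equation}\label{triv}
\alpha_Q(\phi,u)\le\|\phi\|_{-1,5Q}+\ell^{-1}\|u\|_{5Q},\qquad\alpha_Q(0,u)\lesssim\|Du\|_{5Q}.
\end{equation}
Write $N_O(p,b)=\ell^{-1}\|b\|_O+\|Db\|_O+\|p\|_O+\ell\|Dp\|_O$. Clearly $\df_O(0,0;p,b)\lesssim N_O(p,b)$. The converse holds in the interior.

\begin{proposition}[Caccioppoli inequality]\label{cacc}
For $1\le\rho'<\rho\le9$ we have $N_{\rho'Q}(p,b)\lesssim_{\rho,\rho'}\df_{\rho Q}(0,0;p,b)$.
\end{proposition}

\begin{proof}
Normalize $Q$, call the defect $d$, and let $X=(p,Db)$. Only $\|X\|_{\rho'Q}$ needs a bound. Let $\rho'\le\rho_1<\rho_2\le\rho$. Take a cutoff $\eta\in C_c^\infty(\rho_2Q)$ equal to $1$ on $\rho_1Q$, with $|\nabla\eta|\lesssim(\rho_2-\rho_1)^{-1}$. Put $\tau=M/(\rho_2-\rho_1)$, with $M\ge9$, and $w=b+p/(i\tau)$. Then $\|\bD_\tau w-X\|_{\rho Q}\le\tau d$.

Let $\psi\in\cV$ satisfy $\|\bD_\tau\psi\|\le1$. Then $\|\psi\|\le1/\tau$ and $\|\bD_\tau(\eta\psi)\|\lesssim1$. Since also $|w|\le\tau^{-1}|\bD_\tau w|$, the product rule gives
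\[
|\langle\bA\bD_\tau(\eta w),\bD_\tau\psi\rangle|\le|\langle\bA\bD_\tau w,\bD_\tau(\eta\psi)\rangle|+CM^{-1}\|\bD_\tau w\|_{\rho_2Q}.
\]
By the definition of the defect, $|\langle\bA X,\bD_\tau(\eta\psi)\rangle|\lesssim\tau d$. Lemma \ref{freq} now yields
\[
\|X\|_{\rho_1Q}\le\|\bD_\tau(\eta w)\|+\tau d\le\frac CM\|X\|_{\rho_2Q}+\frac{CMd}{\rho_2-\rho_1}.
\]
Choose $M\ge2C$ and apply the standard iteration lemma \cite[Chapter V, Lemma 3.1]{Gia}.
\end{proof}

\subsection{Local ground states}
For $Q\in\Dy$, let $\delta_Q$ be the largest number in $[0,1]$ such that
\begin{equation}\label{delta}
\delta_Q\|u\|_{9Q}^2\le\ell(Q)^2\|Du\|_{9Q}^2\qquad\text{for all }u\in\cV .
\end{equation}
Call $Q$ \emph{good} if $\delta_Q\le\delta_0$, and \emph{bad} otherwise. The small constant $\delta_0=\delta_0(n,s)$ is fixed in the next two lemmas.

\begin{lemma}[A substitute for the constant function]\label{ground}
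Each good cube $Q$ carries a function $h=h_Q\in\cV$ with the following properties. We state them for normalized $Q$, with $\delta=\delta_Q$ and with all norms taken over $8Q$.
\begin{enumerate}
\item[(i)] $\|h\|_\infty\lesssim1$ and $\|Dh\|_2+\|1-|h|\|_2\lesssim\delta^{1/2}$.
\item[(ii)] If $\chi\in W_0^{1,2}(8Q)$, then $\|\chi Dh\|_2\lesssim\|\nabla\chi\|_2$, and $\chi h\in\cV$ obeys the product rule.
\item[(iii)] If $F\in L^s$, $\chi\in W_0^{1,2}(8Q)$ and $\chi_1\in W_0^{1,s}(8Q)$, then
\[
\|(1-|h|^2)F\|_2\lesssim\delta^\theta\|F\|_s,\quad\|F\chi Dh\|_1\lesssim\delta^\theta\|F\|_s\|\nabla\chi\|_2,\quad\|\chi_1Dh\|_2\lesssim\delta^\theta\|\nabla\chi_1\|_s .
\]
\item[(iv)] The functional $c_Q(u)=(u\bar h)_Q/(|h|^2)_Q$ on $\cV$ satisfies $|c_Q(u)|\lesssim(|u|)_Q$ and
\[
\|u-c_Q(u)h\|_s\lesssim\|Du\|_r+\delta^{1/2}|c_Q(u)| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $\delta>0$. Choose $v\in\cV$ with $(|v|)_{9Q}=1$ and $\|Dv\|_{9Q}^2\le2\delta\|v\|_{9Q}^2$. Poincar\'e's inequality for $|v|$ gives $\|1-|v|\|_{9Q}\lesssim\delta^{1/2}\|v\|_{9Q}$, so $\|v\|_{9Q}\lesssim1$ if $\delta_0$ is small. Let $h=v+z$, where $z$ minimizes $\|D(v+z)\|_{9Q}$ over the closure of $\cV_c(9Q)$. Then $\|z\|\lesssim\|Dz\|\le\|Dv\|_{9Q}$, which gives the second bound in (i), even on $9Q$.

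By minimality, $\langle Dh,D\psi\rangle=0$ for $\psi\in\cV_c(9Q)$. By \eqref{bochner}, $|h|^2$ is subharmonic in $9Q$, hence bounded on $8Q$. Taking $\psi=\chi^2h$ with real $\chi\in C_c^\infty(8Q)$ gives $\|\chi Dh\|\le2\|h\nabla\chi\|$. Part (ii) follows by density.

If $\delta=0$, take $v_j$ with $(|v_j|)_{9Q}=1$ and $\|Dv_j\|_{9Q}\to0$. Then $|v_j|\to1$ in $L^2(9Q)$, and $\nabla v_j=\nabla_av_j+iav_j$ is bounded in $L^1_{\rm loc}(\Omega\cap9Q)$. So a subsequence converges almost everywhere in $9Q$, and hence in $L^2(9Q)$. After multiplication by a cutoff it converges in $\cV$ to a function $h$ with $|h|=1$ and $Dh=0$ on $8Q$. Then (i)--(iii) are immediate.

For (iii) with $\delta>0$, let $\|F\|_s=\|\nabla\chi_1\|_s=1$ and $M=\delta^{-1/s}$. Then $M\delta^{1/2}=M^{1-s/2}=\delta^\theta$ and $\|F1_{\{|F|>M\}}\|_2\le M^{1-s/2}$. The first two estimates follow by splitting $F$ at height $M$ and using (i) and (ii). For the third, write $|\chi_1|\le M+(|\chi_1|-M)_+$ and use (i) and (ii), together with
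\[
\|\nabla(|\chi_1|-M)_+\|_2\le|\{|\chi_1|>M\}|^{\theta}\lesssim M^{1-s/2}.
\]

In (iv), we have $(|h|^2)_Q\ge1/2$ for small $\delta_0$, which gives the first bound. Suppose that $c_Q(u)=0$. By \eqref{rules} and the $L^1$ Poincar\'e inequality, $\|u\bar h\|_1\lesssim\|Du\|_1+\delta^{1/2}\|u\|_2$. By (i), the same bound holds for $\|u\|_1$. Sobolev's inequality for $|u|$ then gives
\[
\|u\|_s\lesssim\|u\|_1+\|Du\|_r\lesssim\|Du\|_r+\delta^{1/2}\|u\|_s,
\]
and we absorb the last term. In general, apply this to $u-c_Q(u)h$.
\end{proof}

\begin{lemma}[Packing of good cubes]\label{pack}
Let $0<\vartheta\le1$. The sequence equal to $\delta_Q^\vartheta$ on good cubes and to $0$ on bad cubes is Carleson, with constant depending on $\vartheta$.
\end{lemma}

\begin{proof}
By passing to maximal good subcubes, it suffices to consider a good, normalized top cube $S$. Let $h=h_S$. Let $E\subset S$ be the set where the uncentred maximal function of $(1-|h|)1_{8S}$, taken over cubes, exceeds $1/2$. Then $|E|\le C\delta_0\le1/2$.

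If $Q\subsetneq S$ and $Q\not\subset E$, then $9Q\subset8S$ and $(|h|)_{9Q}\ge1/2$. So \eqref{delta} gives $\delta_Q|Q|\lesssim\ell(Q)^2\|Dh\|_{9Q}^2$. The sum of $\delta_Q|Q|$ over such cubes of side $2^{-j}$ is therefore $O(4^{-j})$. By H\"older's inequality the sum of $\delta_Q^\vartheta|Q|$ is $O(4^{-j\vartheta})$. Thus $S$ and the cubes not contained in $E$ contribute $O(|S|)$. The maximal good cubes contained in $E$ have total measure at most $|S|/2$, and we repeat the argument in each of them.
\end{proof}

\begin{proposition}[Hardy inequality]\label{hardy}
For $u\in\cV$ we have $\displaystyle\sum_{Q\in\Dy}\delta_Q^2\,\ell(Q)^{-2}\|u\|_{9Q}^2\lesssim\|Du\|^2$.
\end{proposition}

\begin{proof}
Let $K\ge10$, to be chosen. For $Q$ of side $\ell$, write $P=\pi_{KQ}|u|=\sigma+\xi\cdot(x-x_Q)$, $v=R_\ell u$, and
\[
e_Q=\ell^{-1}\big(\||u|-P\|_{KQ}+\|u-v\|_{KQ}\big).
\]
By \eqref{LP} and \eqref{dor}, $\sum e_Q^2\lesssim_K\|Du\|^2$. Also $\sigma\ge0$ and $|\xi|\lesssim(|Du|)_{KQ}$.

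Normalize $Q$ and write $e=e_Q$. The constants below do not depend on $K$ until it is chosen. We have $\xi\cdot x\le-K|\xi|/4$ on a subset of $KQ$ of measure $\gtrsim1$. There $|u|-P\ge K|\xi|/4-\sigma$, so
\begin{equation}\label{slope}
K|\xi|\lesssim\sigma+e .
\end{equation}
It follows that $\|u\|_{10Q}+\|v\|_{10Q}+\|P\|_{10Q}\lesssim\sigma+e$. We also have $\sigma\lesssim\|v\|_{9Q}+e$.

Fix $\eta\in C_c^\infty(10Q)$ with $\eta\ge1_{9Q}$. We use \eqref{bochner}, the equation $Hv=u-v$, the bound $\||v|-P\|_{10Q}\le e$, and the identity $\frac12\int P^2\Delta\eta=|\xi|^2\int\eta$. They give
\[
\|Dv\|_{9Q}^2\le\frac12\int|v|^2\Delta\eta+\re\langle u-v,\eta v\rangle\lesssim|\xi|^2+e(\sigma+e).
\]
By \eqref{delta}, $\delta_Q\sigma^2\le C(|\xi|^2+e\sigma+e^2)$.

Choose $K$ so large that \eqref{slope} gives $C|\xi|^2\le\frac12\delta_0(\sigma^2+e^2)$. If $Q$ is bad, we obtain $\sigma\lesssim e$. If $Q$ is good, we multiply by $\delta_Q$ and obtain $\delta_Q^2\sigma^2\lesssim\delta_Q|\xi|^2+e^2$. After rescaling, the sum in the statement is therefore at most a constant times
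\[
\sum_Qe_Q^2+\sum_{Q\text{ good}}\delta_Q|Q|\,(|Du|)_{KQ}^2 .
\]
Lemma \ref{pack} and \eqref{carl} finish the proof.
\end{proof}

\section{Layer potentials and the first order operator}\label{sec4}

The pointwise inequality $|\nabla|\Phi||\le|\bD\Phi|$ shows that $\cE\subset L^{2(n+1)/(n-1)}$ and that $\|\Phi(\cdot,0)\|_{2n/(n-1)}\lesssim\|\Phi\|_\cE$. So we may define the layer potentials as in \cite{Bar,BHLMP1}.

\begin{definition}[Layer potentials]
For $f\in L^2\cap L^{2n/(n+1)}(\Omega)$, let $\cS f=\cL^{-1}\operatorname{Tr}_0^*f$. For $\varphi\in C_c^\infty(\Omega)$, take $\Phi\in C_c^\infty(\Omega\times\R)$ with $\Phi(\cdot,0)=\varphi$. Let $U=\cL^{-1}\bD^*(1_{\{t>0\}}\bA\bD\Phi)$, and let $\mathcal D^+\varphi$ be the restriction of $U-\Phi$ to $t>0$.
\end{definition}

We follow the formalism of \cite{AAM}. Let $\cH=L^2(\Omega)\oplus\overline{D\cV}$, with orthogonal projection $\bP$. The operator
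\[
\Pi=-\begin{pmatrix}0&D^*\\D&0\end{pmatrix}
\]
is self-adjoint and injective on $\cH$. Put
\[
\uA X=((\bA X)_\perp,X_\pl),\qquad\overline\bA X=(X_\perp,(\bA X)_\pl),\qquad B=\bP\,\overline\bA\,\uA^{-1},\qquad T=\Pi B .
\]
Both $\uA$ and $\bP\overline\bA$ are triangular. They are isomorphisms of $\cH$, the first by \eqref{ell} and the second by Lemma \ref{freq} with $\tau=0$. Hence $T$ is closed, densely defined and injective. Explicitly,
\begin{equation}\label{T}
T\uA X=-\big(D^*(\bA X)_\pl,\,DX_\perp\big)
\end{equation}
for those $X\in\cH$ with $X_\perp\in\cV$ and $D^*(\bA X)_\pl\in L^2$.

\begin{lemma}[Bisectoriality]\label{bisect}
For real $\tau\ne0$, $\|(i\tau+T)^{-1}\|\lesssim1/|\tau|$. The adjoint $T^*$ is similar to $-T'$, where $T'$ is built in the same way from $\bA^*$.
\end{lemma}

\begin{proof}
Put $w=X_\perp/(i\tau)$. By \eqref{T}, the equation $(i\tau+T)\uA X=g$ is equivalent to
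\[
X=\bD_\tau w+(0,g_\pl/(i\tau)),\qquad\bD_\tau^*\bA X=\bD_\tau^*(g_\perp/(i\tau),0).
\]
By Lemma \ref{freq} there is a unique solution, and $\|X\|\lesssim\|g\|/|\tau|$. Next let $J=\diag(-1,I)$. Block multiplication gives $B^*=JB'J$, where $B'$ is built from $\bA^*$. Since $\Pi J=-J\Pi$, the operator $T^*=B^*\Pi$ is similar to $\Pi B^*=-JT'J$.
\end{proof}

Let $\Theta_t=tT(1+t^2T^2)^{-1}$. Lemma \ref{bisect} and the identity $\Pi v=TB^{-1}v$ give
\begin{equation}\label{three}
\|\Theta_tg\|\lesssim\|g\|,\qquad\|\Theta_tg\|\lesssim t\|Tg\|,\qquad\|\Theta_t\Pi v\|\lesssim t^{-1}\|v\| .
\end{equation}
Also $\|\Theta_tg\|\approx\|\Theta_\ell g\|$ for $\ell\le t\le2\ell$. All our results come from the following theorem.

\begin{theorem}[Quadratic estimate]\label{QE}
For $g\in\cH$ we have $\int_0^\infty\|\Theta_tg\|^2\,\frac{dt}t\lesssim\|g\|^2$.
\end{theorem}

\emph{In the flat case, Theorem \ref{QE} is known}; see \cite{AKM}, \cite[Section 3]{AAM}, or the direct proof in \cite{AAM2}. We use that case in Lemma \ref{flat}.

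We record the equation satisfied by the layer potentials. We say that a function $G:\R\to\cH$ \emph{has source $g\in\cH$} if, for all real $\zeta\in C_c^\infty(\R)$ and all $v\in\dom\Pi=\dom T^*$,
\begin{equation}\label{weak}
\int_\R\big(-\zeta'(t)\langle G(t),v\rangle+\zeta(t)\langle BG(t),\Pi v\rangle\big)\,dt=\zeta(0)\langle g,v\rangle .
\end{equation}

\begin{lemma}[Sources of the layer potentials]\label{source}
The function $\uA\bD\cS f\in L^2(\R;\cH)$ has source $-(f,0)$. With $U,\Phi$ as in the definition of $\mathcal D^+\varphi$, the function $\uA(\bD U-1_{\{t>0\}}\bD\Phi)\in L^2(\R;\cH)$ has source $\Pi(\varphi,0)$.
\end{lemma}

\begin{proof}
Write $G=\uA X$. For $v=(v_\perp,0)$, the left side of \eqref{weak} is $-\iint\bA X\cdot\overline{\bD(\zeta v_\perp)}$. This equals $-\zeta(0)\langle f,v_\perp\rangle$ in the first case and $0$ in the second. For $v=(0,v_\pl)$, the left side is
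\[
-\int\big(\zeta'\langle X_\pl,v_\pl\rangle+\zeta\langle X_\perp,D^*v_\pl\rangle\big)\,dt .
\]
By integration by parts and density, this vanishes for $X\in\bD\cE$. For $X=-1_{\{t>0\}}\bD\Phi$ it equals $-\zeta(0)\langle D\varphi,v_\pl\rangle$.
\end{proof}

\section{Square function bounds via a $Tb$ argument}\label{sec5}

In this section we prove Theorem \ref{QE}.

\subsection{Reduction to local defects}

\begin{proposition}[Gluing local solutions]\label{glue}
For $\phi\in L^2(\Omega)$, $u\in\cV$ and $\ell\in2^{\mathbb Z}$,
\[
\|\Theta_\ell(\phi,Du)\|^2\lesssim\sum_{\ell(Q)=\ell}\alpha_Q(\phi,u)^2 .
\]
\end{proposition}

\begin{proof}
Let $\ell=1$. Choose pairs $(p_Q,b_Q)$ whose defects $d_Q=\df_{5Q}(\phi,u;p_Q,b_Q)$ have $\sum d_Q^2$ arbitrarily close to the right side. Take a smooth partition of unity $\eta_Q\in C_c^\infty(2Q)$ with bounded gradients, and set $(p,b)=\sum\eta_Q(p_Q,b_Q)$. By Proposition \ref{cacc}, $N_{2Q}(p_Q,b_Q)\lesssim d_Q+\|\phi\|_{5Q}+\|u\|_{5Q}$. Hence $p,b\in\cV$.

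If $2R$ meets $2Q$, then $3Q\subset5R$. So $\df_{3Q}(0,0;p_R-p_Q,b_R-b_Q)\le d_Q+d_R$, and Proposition \ref{cacc} gives $N_{2Q}(p_R-p_Q,b_R-b_Q)\lesssim d_Q+d_R$. On $2Q$ we have
\[
(p-p_Q,b-b_Q)=\sum_R\eta_R(p_R-p_Q,b_R-b_Q).
\]
Therefore $\df_{2Q}(\phi,u;p,b)\lesssim\sum_{2R\cap2Q\ne\emptyset}d_R$. Splitting test functions as $\psi=\sum\eta_Q\psi$, we obtain
\[
d:=\df_{\R^n}(\phi,u;p,b)\lesssim\Big(\sum d_Q^2\Big)^{1/2}.
\]

Let $k=\bA(p,Db)$. By Lemma \ref{freq} there is $w\in\cV$ with $L_1w=D^*k_\pl$ and $\|\bD_1w\|\lesssim d$. Put $X=(p,Db)-\bD_1w$. Then $D^*(\bA X)_\pl=-i(\bA\bD_1w)_\perp$ and $DX_\perp=Dp-iDw$. By \eqref{T}, $\|T\uA X\|\lesssim d$.

By the Riesz representation theorem, $\phi-k_\perp=\phi_0+D^*D\phi_0$ with $\|\phi_0\|+\|D\phi_0\|\lesssim d$. Hence
\[
(\phi,Du)=\uA X+\big(\phi_0+(\bA\bD_1w)_\perp,\,0\big)-\Pi(u-b+w,\,D\phi_0).
\]
By \eqref{three}, $\Theta_1$ maps each of the three terms to a function of norm $O(d)$.
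\end{proof}

\subsection{Control of the auxiliary square functions}
We first extract a Carleson sequence from the flat case. Let $\df^0$ denote the flat defect, and set
\[
\beta_Q=|Q|^{-1/2}\sup_{q\in\C^{n+1},\,|q|=1}\ \inf_{p,b}\ \df^0_{7Q}\big(q_\perp,\,q_\pl\cdot(x-x_Q);\,p,b\big).
\]

\begin{lemma}[The flat Carleson measure]\label{flat}
The sequence $\beta_Q^2$ is Carleson. In particular, $\beta_Q\lesssim1$.
\end{lemma}

\begin{proof}
All operators in this proof are flat. It suffices to treat each vector $q$ of a basis. Fix $S\in\Dy$ and a standard cutoff $\zeta\in C_c^\infty(8S)$ equal to $1$ on $7S$. Put $\phi=\zeta q_\perp$, $u=\zeta q_\pl\cdot(x-x_S)$ and $g=(\phi,\nabla u)$. Then $\|g\|^2\lesssim|S|$.

The function $g_\ell=(1+\ell^2T^2)^{-1}g$ satisfies $\ell Tg_\ell=\Theta_\ell g$ and $g_\ell=g-\Pi v$, where $v=\ell B\Theta_\ell g$. Thus $g_\ell=\uA(p,\nabla b)$ with $b=u+v_\perp$ and $p\in W^{1,2}$. By \eqref{T}, for $Q$ of side $\ell$,
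\[
\df^0_{7Q}(\phi,u;p,b)\lesssim\ell^{-1}\|v\|_{7Q}+\|\Theta_\ell g\|_{7Q}.
\]
Adding the same constant to $u$ and $b$ on $7Q$ does not change the flat defect, so we may replace $x_S$ by $x_Q$. Summing over $Q\in\Dy(S)$ gives the bound $C\sum_{\ell\in2^{\mathbb Z}}\|\Theta_\ell g\|^2$. This is $O(|S|)$ by the flat case of Theorem \ref{QE}.
\end{proof}

For $f\in L^2(\Omega)$ and $Q\in\Dy$, define
\[
\mu_Q(f)=\inf_{g\in\cV}\big(\ell(Q)\|Dg\|_{9Q}+\|f-g\|_{-1,8Q}\big).
\]
For vector-valued $f$ we add over the components. If $Q$ is good, define also
\[
\kappa_Q=\beta_Q+\delta_Q^\theta,\qquad\eps_Q(f)=\mu_Q(f)+\kappa_Q|Q|^{1/2}(|f|^r)_{8Q}^{1/r}.
\]
These seminorms depend only on $f|_{8Q}$, and are $O(\|f\|_{8Q})$. The choice $g=R_\ell f$, with $\ell=\ell(Q)$, gives $\mu_Q(f)\le2\ell\|DR_\ell f\|_{9Q}$. So \eqref{LP}, \eqref{carl} and Lemmas \ref{pack} and \ref{flat} yield
\begin{equation}\label{aux}
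\sum_Q\mu_Q(f)^2+\sum_{Q\text{ good}}\eps_Q(f)^2\lesssim\|f\|^2 .
\end{equation}

\begin{lemma}[Weak approximation by multiples of $h_Q$]\label{weakapp}
Let $Q$ be normalized and $f\in L^2(\Omega)$. If $Q$ is bad, then $\|f\|_{-1,8Q}\lesssim\mu_Q(f)$. If $Q$ is good, there is $q\in\C$ with
\[
\|f-qh_Q\|_{-1,8Q}\lesssim\mu_Q(f),\qquad|q|\lesssim\|f\|_{L^1(8Q)}+\mu_Q(f).
\]
\end{lemma}

\begin{proof}
Let $g\in\cV$. If $Q$ is bad, then $\|g\|_{9Q}\lesssim\|Dg\|_{9Q}$, which proves the first claim. If $Q$ is good, Lemma \ref{ground}(iv) and \eqref{delta} give
\[
\|g-c_Q(g)h_Q\|_{8Q}\lesssim\|Dg\|_{8Q}+\delta_Q^{1/2}\|g\|_Q\lesssim\|Dg\|_{9Q}.
\]
So $\min_q\|f-qh_Q\|_{-1,8Q}\lesssim\mu_Q(f)$. To bound a minimizing $q$, test $f-qh_Q$ against $\eta h_Q$, where $\eta\in C_c^\infty(2Q)$ and $\eta\ge1_Q$.
\end{proof}

\begin{lemma}[Transplanting flat solutions]\label{trans}
Let $Q$ be good and normalized, and let $h=h_Q$. Then $\alpha_Q\big(q_\perp h,(q_\pl\cdot x)h\big)\lesssim\kappa_Q|q|$ for all $q\in\C^{n+1}$.
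\end{lemma}

\begin{proof}
Let $|q|=1$, $\delta=\delta_Q$ and $\beta_Q<d\le\beta_Q+1$. Choose $(p_0,b_0)$ with $\df^0_{7Q}(q_\perp,q_\pl\cdot x;p_0,b_0)<d$. Replace $p_0$ by its mean over $7Q$. Then, by solving a Dirichlet problem in $7Q$, correct $b_0$ so that $F=A(p_0,\nabla b_0)$ satisfies $\dv F_\pl=0$ there. Each change is $O(d)$ in $W^{1,2}(7Q)$, so the flat defect remains $O(d)$.

The flat case of Proposition \ref{cacc} and Meyers' estimate give $|p_0|+\|b_0\|_{W^{1,s}(6Q)}\lesssim1$. Multiply $b_0$ by a cutoff in $C_c^\infty(6Q)$ equal to $1$ on $5Q$, and set $p=p_0h$ and $b=b_0h$. By Lemma \ref{ground}, $p,b\in\cV$ and
\[
\|(q_\pl\cdot x)h-b\|_{5Q}\lesssim d,\qquad\|Dp\|_{5Q}\lesssim\delta^{1/2},\qquad\|b_0Dh\|\lesssim\delta^\theta .
\]
Consequently $k=\bA(p,Db)$ equals $h\,(F,F')$ up to an error $O(\delta^\theta)$ in $L^2(5Q)$. Here $F'$ is the last component of $\bA(p_0,\nabla b_0,0)$, and $F,F'$ are $O(1)$ in $L^s(5Q)$.

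Let $\psi\in\cV_c(5Q)$ have norm at most $1$ in $\cV$. By \eqref{rules} and Lemma \ref{ground}(ii) applied to $|\psi|$, the function $\chi=\bar h\psi$ is $O(1)$ in $W_0^{1,2}(5Q)$. Hence
\[
\langle q_\perp h-k_\perp,\psi\rangle=\langle q_\perp-F_\perp,\chi\rangle+O(\delta^\theta)=O(d+\delta^\theta).
\]
Since $\bar h\nabla_a\psi=\nabla\chi-\psi\overline{\nabla_ah}$ and $|Wh|\le|Dh|$, we also have
\[
\langle k_\pl,D\psi\rangle=\langle F_\pl,\nabla\chi\rangle+O\Big(\int(|F|+|F'|)\,|\psi|\,|Dh|\Big)+O(\delta^\theta).
\]
The first term on the right is zero, and the second is $O(\delta^\theta)$ by Lemma \ref{ground}(iii). So $(p,b)$ has defect $O(d+\delta^\theta)$ on $5Q$. Let $d\downarrow\beta_Q$.
\end{proof}

The next proposition says that on a good cube only one direction remains to be controlled.

\begin{proposition}[Control on a hyperplane]\label{hyper}
If $Q$ is good and $c_Q(u)=0$, then $\alpha_Q(\phi,u)\lesssim\eps_Q(\phi)+\eps_Q(Du)$.
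\end{proposition}

\begin{proof}
Normalize $Q$ and write $h=h_Q$. Lemmas \ref{weakapp} and \ref{trans}, with \eqref{triv}, give $\alpha_Q(\phi,0)\lesssim\eps_Q(\phi)$.

Let $e=\eps_Q(Du)$ and $\nu=\|Du\|_{L^r(8Q)}$, so that $\kappa_Q\nu\lesssim e$. By Lemma \ref{ground}(iv), $\|u\|_{L^s(8Q)}\lesssim\nu$. Apply Lemma \ref{weakapp} to each component of $\nabla_au$. We get $q\in\C^n$ with $\|\nabla_au-qh\|_{-1,8Q}\lesssim e$ and $|q|\lesssim\nu+e$.

Let $z=u\bar h-q\cdot x$. For $\chi\in C_c^\infty(8Q)$ with $\|\nabla\chi\|\le1$, \eqref{rules} gives
\[
\langle\nabla z,\chi\rangle=\langle\nabla_au-qh,h\chi\rangle+q\int(|h|^2-1)\bar\chi+\int u\,\overline{\nabla_ah}\,\bar\chi .
\]
By parts (ii), (i) and (iii) of Lemma \ref{ground} respectively, the three terms are $O(e)$, $O(\delta_Q^{1/2}|q|)$ and $O(\delta_Q^\theta\nu)$. All are $O(e)$. Since $(z)_Q=0$, Ne\v cas' inequality gives $\|z\|_{8Q}\lesssim e$. By Lemma \ref{ground}(iii) again,
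\[
\|u-(q\cdot x)h\|_{8Q}=\|hz+(1-|h|^2)u\|_{8Q}\lesssim e .
\]
Now \eqref{triv} and Lemma \ref{trans} give $\alpha_Q(0,u)\lesssim e+\kappa_Q|q|\lesssim e$.
\end{proof}

\subsection{The testing functions and their properties}
Let $m_Q=\delta_Q\ell(Q)^{n-2}$. Put $\gamma_Q=0$ if $Q$ is bad, and
\[
\gamma_Q=\inf\big\{\alpha_Q(0,b)^2+\eps_Q(Db)^2:b\in\cV,\ c_Q(b)=1\big\}
\]
if $Q$ is good. The choice $b=h_Q$ and \eqref{triv} show that $\gamma_Q\lesssim m_Q$.

\begin{lemma}[Reduction to a scalar weight]\label{scalar}
For good $Q$ and $u\in\cV$,
\[
\alpha_Q(0,u)^2+\eps_Q(Du)^2\approx\gamma_Q(|u|)_Q^2+\eps_Q(Du)^2 .
\]
\end{lemma}

\begin{proof}
Normalize $Q$ and let $c=c_Q(u)$. If $c_Q(b)=1$, Proposition \ref{hyper} applies to $u-cb$ and gives
\[
\alpha_Q(0,u)\lesssim|c|\big(\alpha_Q(0,b)+\eps_Q(Db)\big)+\eps_Q(Du).
\]
Take the infimum over $b$ and use $|c|\lesssim(|u|)_Q$. This proves one inequality.

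Conversely, $\gamma_Q|c|^2\le\alpha_Q(0,u)^2+\eps_Q(Du)^2$ by homogeneity. Lemma \ref{ground}(iv) gives $(|u|)_Q\lesssim|c|+\|Du\|_{L^r(8Q)}$. Since $\gamma_Q\lesssim\delta_Q\le\kappa_Q^2$, we have $\gamma_Q\|Du\|_{L^r(8Q)}^2\lesssim\eps_Q(Du)^2$.
\end{proof}

\begin{proposition}[Testing functions]\label{test}
For each good $S$ there is $b\in\cV$ with
\[
\|Db\|_{8S}^2+\ell(S)^{-2}\|1-|b|\|_{8S}^2+\sum_{Q\in\Dy(S)}\gamma_Q(|b|)_Q^2\lesssim m_S .
\]
\end{proposition}

\begin{proof}
Normalize $S$, and let $h=h_S$ and $F=1_{8S}\bA(0,Dh)$. Solve $L_1w=-D^*F_\pl$, so that $\|\bD_1w\|^2\lesssim m_S$. Put $b=h+w$ and $p=iw$. The first two terms are bounded by Lemma \ref{ground}(i).

The field $k=\bA(p,Db)$ satisfies $\|k\|_{8S}^2\lesssim m_S$, and $D^*k_\pl=i(\bA\bD_1w)_\perp$ in $8S$. Using $(p,b)$ as a competitor, we get $\alpha_Q(k_\perp,b)\lesssim\ell(Q)\|\bD_1w\|_{5Q}$ for $Q\in\Dy(S)$. If such a $Q$ is good, then $\alpha_Q(k_\perp,0)\lesssim\eps_Q(k_\perp)$ by Proposition \ref{hyper}. Lemma \ref{scalar} therefore gives
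\[
\gamma_Q(|b|)_Q^2\lesssim\ell(Q)^2\|\bD_1w\|_{5Q}^2+\eps_Q(1_{8S}k_\perp)^2+\eps_Q(1_{8S}Db)^2 .
\]
We sum over $Q$, using a geometric series for the first term and \eqref{aux} for the others.
\end{proof}

\subsection{Proof of the square function bound}
It remains to pass from the testing functions to general $u$. This is where $\delta_Q$ is improved to $\delta_Q^2$.

\begin{proposition}[Embedding for the scalar weight]\label{bell}
For $u\in\cV$ we have $\sum_Q\gamma_Q(|u|)_Q^2\lesssim\|Du\|^2$.
\end{proposition}

\begin{proof}
Fix $\ell_0\in2^{\mathbb Z}$, and consider only cubes of side at least $\ell_0$. For a real affine function $P$, write $[P]_Q=\ell(Q)^{-1}\|P\|_Q$. Define
\[
Y_S(P)=\inf\Big\{\sum_{Q\subseteq S}\gamma_Q(P_Q)_Q^2+\sum_{Q\subsetneq S}[P_Q-P_{\widehat Q}]_Q^2\Big\},
\]
where the infimum runs over all families of real affine functions $P_Q$ with $P_S=P$. Each $Y_S$ is a non-negative quadratic form, and
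\begin{equation}\label{rec}
Y_S(P)=\gamma_S(P)_S^2+\sum_{\widehat Q=S}\ \inf_{P'}\big(Y_Q(P')+[P'-P]_Q^2\big).
\end{equation}
The sum is empty if $\ell(S)=\ell_0$.

\textbf{Step 1.} We claim that, with $C_1$ independent of $\ell_0$,
\begin{equation}\label{Ybound}
Y_S(P)\le C_1\delta_S[P]_S^2 .
\end{equation}
If $S$ is bad, take $P_Q=0$ for all $Q\ne S$. This gives $Y_S(P)\le4[P]_S^2$, which suffices since $\delta_S>\delta_0$.

Let $S$ be good and normalized. We may assume that $\sup_{2S}|P|=1$, so that $[P]_S\approx1$. With $b$ from Proposition \ref{test}, take $P_Q=\pi_Q(|b|P)$ for $Q\ne S$. Then $|(P_Q)_Q|\le(|b|)_Q$. Since also $\gamma_S\lesssim\delta_S$, the first sum in the definition of $Y_S$ is $O(\delta_S)$.

For the second sum, let $z=\zeta\,(|b|-1)P$, where $\zeta\in C_c^\infty(2S)$ is a cutoff equal to $1$ on $S$. Then $\|z\|_{W^{1,2}}^2\lesssim\delta_S$ and $P_Q=P+\pi_Qz$. The children of $S$ contribute $O(\|z\|^2)$. For the other cubes,
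\[
[P_Q-P_{\widehat Q}]_Q\le\ell(Q)^{-1}\|z-\pi_{\widehat Q}z\|_Q ,
\]
so they contribute $O(\|\nabla z\|^2)$ by \eqref{dor}. This proves \eqref{Ybound}.

\textbf{Step 2.} Let $P,P',P''$ be real affine functions. By the Cauchy--Schwarz inequality for $Y_Q$ and by \eqref{Ybound},
\begin{align*}
Y_Q(P'')&\le Y_Q(P')+2\,Y_Q(P'')^{1/2}\,Y_Q(P''-P')^{1/2}\\
&\le Y_Q(P')+\tfrac12[P''-P']_Q^2+2C_1^2\delta_Q^2[P'']_Q^2\\
&\le Y_Q(P')+[P'-P]_Q^2+[P''-P]_Q^2+2C_1^2\delta_Q^2[P'']_Q^2 .
\end{align*}
Now put $P_Q=\pi_Q|u|$ for every $Q$. For each child $Q$ of $S$, use the last inequality with $P=P_S$ and $P''=P_Q$, and take the infimum over $P'$. By \eqref{rec},
\[
\gamma_S(|u|)_S^2\le Y_S(P_S)-\sum_{\widehat Q=S}Y_Q(P_Q)+\sum_{\widehat Q=S}\big([P_Q-P_S]_Q^2+2C_1^2\delta_Q^2[P_Q]_Q^2\big).
\]
Sum this over all $S$ with $\ell_0\le\ell(S)\le\ell_1$. The terms involving $Y$ telescope to the top generation, whose total is at most $C_1\ell_1^{-2}\|u\|^2$ by \eqref{Ybound}. The terms $[P_Q-P_S]_Q^2$ add up to $O(\|\nabla|u|\|^2)$ by \eqref{dor}. Since $[P_Q]_Q\le\ell(Q)^{-1}\|u\|_Q$, the remaining terms add up to $O(\|Du\|^2)$ by Proposition \ref{hardy}. Let $\ell_1\to\infty$ and $\ell_0\to0$.
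\end{proof}

\begin{proof}[Proof of Theorem \ref{QE}]
By density and Fatou's lemma we may assume that $g=(\phi,Du)$ with $u\in\cV$. By Proposition \ref{glue}, it suffices to show that $\sum_Q\alpha_Q(\phi,u)^2\lesssim\|\phi\|^2+\|Du\|^2$.

If $Q$ is bad, \eqref{triv} and Lemma \ref{weakapp} give
\[
\alpha_Q(\phi,u)^2\lesssim\mu_Q(\phi)^2+\delta_Q^2\ell(Q)^{-2}\|u\|_{9Q}^2 .
\]
If $Q$ is good, Proposition \ref{hyper} and Lemma \ref{scalar} give
\[
\alpha_Q(\phi,u)^2\lesssim\eps_Q(\phi)^2+\eps_Q(Du)^2+\gamma_Q(|u|)_Q^2 .
\]
These terms are summed by \eqref{aux} and Propositions \ref{hardy} and \ref{bell}.
\end{proof}

\section{Control of slices and proofs of the main results}\label{sec6}

Theorem \ref{QE} applies to $\bA^*$ as well. By Lemma \ref{bisect}, both $T$ and $T^*$ therefore satisfy the quadratic estimate. McIntosh's theorem \cite{McI,ADM} now shows that the injective bisectorial operator $T$ has a bounded holomorphic functional calculus. It also gives $\int_0^\infty\|\psi(tT)g\|^2\frac{dt}t\approx\|g\|^2$ whenever $\psi$ is holomorphic on a larger bisector, has power decay at $0$ and $\infty$, and does not vanish identically on either sector.

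Let $\chi^\pm$ be the indicator function of $\{\pm\re z>0\}$, and define $E(t)=\pm(e^{-tz}\chi^\pm)(T)$ for $\pm t>0$. These operators are uniformly bounded. They tend strongly to $0$ as $|t|\to\infty$, and to $\pm\chi^\pm(T)$ as $t\to0^\pm$. Moreover $\partial_tE=-TE$ for $t\ne0$, and for $m\ge1$,
\begin{equation}\label{Esq}
\int_\R\|t^m\partial_t^mE(t)g\|^2\,\frac{dt}{|t|}\approx_m\|g\|^2 .
\end{equation}

\begin{lemma}[Representation formula]\label{rep}
If $G\in L^2(\R;\cH)$ has source $g$, then $G(t)=E(t)g$ for almost every $t$.
\end{lemma}

\begin{proof}
Since $E(0^+)-E(0^-)=I$, the function $E(t)g$ also has source $g$. So $Z=G-Eg$ satisfies $\int\langle Z,(-\partial_t+T^*)v\rangle\,dt=0$, by density, for every Schwartz function $v$ with values in $\dom T^*$.

Let $g'\in\cH$ and $\hat\zeta\in C_c^\infty(\R\setminus\{0\})$. Taking $\hat v(\tau)=\hat\zeta(\tau)(-i\tau+T^*)^{-1}g'$ gives $\int\langle Z,g'\rangle\bar\zeta\,dt=0$. Thus $\langle Z(t),g'\rangle$ is a polynomial in $t$. It is also the sum of an $L^2$ function and a function that vanishes at infinity, so it is zero.
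\end{proof}

\begin{proof}[Proof of Theorems \ref{thmB} and \ref{thmC}]
Lemmas \ref{source} and \ref{rep} give
\[
\bD\cS_tf=-\uA^{-1}E(t)(f,0),\qquad t\ne0 .
\]
So Theorem \ref{thmB} follows from \eqref{Esq}. The upper bound on slices and the existence of limits follow from the properties of $E(t)$. The lower bound on slices follows from $E(0^+)-E(0^-)=I$.

For the double layer potential, put $v=B^{-1}(\varphi,0)$. Then $\|v\|\lesssim\|\varphi\|$ and $\Pi(\varphi,0)=Tv$. The same two lemmas give
\[
\uA\bD\mathcal D^+_t\varphi=E(t)Tv=-\partial_tE(t)v,\qquad t>0,
\]
and \eqref{Esq} yields the square function bound. Since $(B\uA X)_\perp=X_\perp$, the function $\mathcal D_t^+\varphi+(BE(t)v)_\perp$ does not depend on $t>0$. It is zero, because $\mathcal D^+\varphi\in L^{2(n+1)/(n-1)}$ and $E(t)v\to0$ as $t\to\infty$. Hence $\|\mathcal D_t^+\varphi\|\lesssim\|\varphi\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
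Take $\Omega=\R^n$, $a=0$, $W=|B_1|+|B_2|+|V|^{1/2}$ and
\[
\bA=\begin{pmatrix}A&B_1/W\\B_2^{\top}/W&V/W^2\end{pmatrix},
\]
with $0/0=0$ and with the $t$ component listed first. Then \eqref{gen} is the operator \eqref{op}. By \eqref{fb}, the $L^2$ norm of an element of $\cH$ is comparable to that of its first $n+1$ components. So $\cE=Y^{1,2}$ with equivalent norms, and $\bD$ may be replaced by $\nabla$ in the conclusion of Theorem \ref{thmB}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{kato}]
Take $\bA=\diag(1,\mathsf d)$. The form \eqref{gen} is coercive, so $\Gamma\le1/\lambda$. Here $T(u,F)=-(D^*\mathsf dF,Du)$. Thus $T^2$ is block diagonal, and its first block is $L$. The operator $\chi^+(T)-\chi^-(T)$ is a bounded involution. Hence $\dom\sqrt{T^2}=\dom T$ and $\|\sqrt{T^2}g\|\approx\|Tg\|$. Apply this to $g=(u,0)$.
\end{proof}

\end{document}
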